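\documentclass[12pt,leqno]{article}
\usepackage{amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\crit}{{\rm crit}}
\newcommand{\lh}{{\rm lh}}
\newcommand{\Ult}{{\rm Ult}}
\newcommand{\Col}{{\rm Col}}
\newcommand{\res}{\upharpoonright}

\begin{document}
\setcounter{section}{-1}

\begin{center}
{\Large \bf Correctness of the core model\\ in the presence of Woodin cardinals}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction.}

We determine how much projective truth is captured by the core model $K$ which Schindler \cite{Sch} constructs in a universe with finitely many Woodin cardinals.

\begin{thm}\label{main}
Let $0<n<\omega$. Assume that there are $n$ Woodin cardinals with a measurable cardinal above them, and that $M_{n+1}^\#$ does not exist. Then $K$ is $\Sigma^1_{n+3}$ correct: every $\Sigma^1_{n+3}$ statement about a real of $K$ has the same truth value in $K$ and in $V$.
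\end{thm}

The proof relativizes to the core model $K(z)$ over any real $z$ for which $M_{n+1}^\#(z)$ does not exist. The index $n+3$ is optimal. The assertion that the canonical $\Sigma^1_{n+3}$ formula defines a good well-order of the reals is $\Pi^1_{n+4}$, holds in $K$, and fails in $V$ if ${\sf CH}$ does. On the other side, $\Sigma^1_{n+2}$ correctness follows just from the closure of $K$ under $M_n^\#$.

The case $n=0$, with a second measurable cardinal, is Steel's theorem \cite[Theorem 7.9]{CMIP}. It extends work of Jensen and Mitchell and uses ideas of Magidor and Hjorth concerning the second uniform indiscernible. For $n>0$, the journal version of \cite{Sch} derives an optimal correctness result from an extra assumption, the Iterability Inheritance Hypothesis. The idea of obtaining correctness from the inheritance of iterability is thus Schindler's. We neither assume his hypothesis nor claim to verify it in his formulation. Instead we prove an inheritance theorem, Theorem \ref{inherit}, which suffices. The argument treats odd and even $n$ alike. For instance, with two Woodin cardinals it gives $\Sigma^1_5$ correctness. Section 4 draws a consequence for the separation property.

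Here is the main point. By \cite{Iter}, a countably closed extender acts on $K$ as an iteration. In an iteration tree, however, an extender gets applied to a model to which it does not belong. As $K$ need not have full covering, this may create generators for the core model of that model arbitrarily high up. We therefore work with $H_{\sigma^+}$, where $\sigma$ is singular of cofinality $\omega_1$, and we lengthen every extender so that it has strength $\sigma$. Below the relevant image of $\sigma$ the two models agree, so the extender acts on both in the same way. Above it, weak covering leaves no room for new generators. Finally, countable sets are bounded in $\sigma$, and this lets us replace a whole iteration by one short extender of $K$.

Premice are as in \cite{FSIT} and \cite{Outline}, and $n>0$ is fixed from now on. An extender is {\em nice} if it is short and its length and strength are the same inaccessible cardinal. We say that $\kappa$ is {\em $A$-strong up to} $\eta$ if for every $\xi<\eta$ some extender $E\in V_\eta$ with critical point $\kappa$ and strength at least $\xi$ satisfies $i_E(A\cap V_\kappa)\cap V_\xi=A\cap V_\xi$.

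\begin{defn}
Let ${\cal P}$ be a passive premouse of limit height $\eta$. A {\em ${\cal Q}$-structure for} ${\cal P}$ is an $\eta$-sound premouse ${\cal Q}\trianglerighteq{\cal P}$ which has $\eta$ as a cutpoint, is $n$-small above $\eta$, and is the first level over which $\eta$ definably fails to be Woodin. (A projectum below $\eta$ counts as a failure.)

A countable ${\cal Q}$-structure is {\em plausible} if it is $\Pi^1_{n+1}$ iterable above $\eta$ in the sense of \cite{PWIM} and \cite{MSW}. A countable normal tree ${\cal U}$ with a last model is {\em plausible} if for each limit $\alpha<\lh({\cal U})$ some initial segment of ${\cal M}^{\cal U}_\alpha$ is a plausible ${\cal Q}$-structure for ${\cal M}({\cal U}\res\alpha)$.
\end{defn}

\begin{defn}\label{frame}
A {\em frame} is a transitive structure $(H;\in,K^H)$ which satisfies ${\sf ZFC}^-$ in the expanded language together with the following statements.

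(a) There is a largest cardinal $\sigma=\sigma^H$, $V_\sigma$ exists and has size $\sigma$, and ${\rm cf}(\sigma)=\omega_1$.

(b) $K^H$ is a premouse containing all the ordinals, and $\sigma$ is its largest cardinal.

(c) If $\eta\leq\sigma$ is a limit of inaccessibles, then there are a ${\cal Q}$-structure ${\cal Q}\triangleleft K^H$ for $K^H||\eta$ and a set $A\subset V_\eta$, definable over ${\cal Q}$, such that no $\kappa<\eta$ is $A$-strong up to $\eta$.
\end{defn}

\begin{defn}
Let $H$ be a frame, and let $\sigma=\sigma^H$. A $(\kappa,\sigma)$-extender $E$ of $H$ is {\em full} if, in $H$, we have $\sigma\leq i_E(\kappa)$, $V_\sigma\subset i_E(V_\kappa)$, and $i_E(K^H||\kappa)||\sigma=K^H||\sigma$.

A {\em full tree} on $H$ is an iteration tree of length at most $\omega$, with models $H_k$, extenders $E_k$, and embeddings $i_{lk}$, which has the following properties. Write $\sigma_k=\sigma^{H_k}$ and $\kappa_k=\crit(E_k)$. Then $E_k$ is full in $H_k$, $\kappa_k<\sigma_l$ where $l$ is the predecessor of $k+1$, and the critical points increase strictly along every branch.
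\end{defn}

Full trees need not be normal. The limit model along a branch $b$ is denoted by $H_b$. Since $\sigma_{k+1}=i_{l,k+1}(\sigma_l)>i_{l,k+1}(\kappa_k)\geq\sigma_k$, an induction shows that
\begin{equation}\label{agree}
\sigma_m<\sigma_k,\quad V_{\sigma_m}^{H_m}=V_{\sigma_m}^{H_k},\quad K^{H_m}||\sigma_m=K^{H_k}||\sigma_m\qquad\mbox{for }m<k.
\end{equation}

\begin{defn}
Let $E$ be a full extender of a frame $H$, and let $\sigma=\sigma^H$. A normal tree ${\cal U}$ on $K^H$ with a last model {\em absorbs} $E$ if all its extenders have length $>\sigma$, its main branch does not drop, and its main branch embedding agrees with $i_E^H$ on $(K^H||\sigma)\cup\{K^H||\sigma\}$.

A countable frame $H$ is {\em good} if

(a) all ${\cal Q}$-structures which are initial segments of $K^H$ are plausible, and

(b) every model $H'$ of a finite putative full tree on $H$ is well-founded, and every full extender of $H'$ is absorbed by a plausible tree whose tree order and sequence of extenders belong to $H'$.
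\end{defn}

\section{Preliminaries.}

Until the end of Section 3 we assume the hypotheses of Theorem \ref{main}. Let $\delta$ be the least of the Woodin cardinals, and let $\Omega$ be the measurable cardinal above them. Only $K||\delta$ will be needed, so we write $K$ for $K||\delta$. For measurable $\kappa<\delta$, $K||\kappa$ is the usual core model of height $\kappa$, with iteration strategies guided by $M_n^\#$; cf.~\cite{Sch} and \cite{CMMW}.

We shall use the following known results.

\bigskip
{\bf F1.} $K$ is an $(n+1)$-small model of ${\sf ZFC}$ without Woodin cardinals, and it is iterable for normal trees in $V_\delta$. Both $V_\delta$ and $K$ are closed under $M_n^\#$. (Cf.~\cite{Sch}, \cite{CMMW}.)

\bigskip
{\bf F2.} Let $g$ be $\Col(\omega,\eta)$-generic over $V$, where $\eta<\delta$. Then $\Sigma^1_{n+2}$ statements are absolute between $K$, $V$, $K[g]$, and $V[g]$. For each $\Sigma^1_{n+2}$ formula there is a tree in $K$ whose projection is the set defined by that formula, both in $K$ and in $K[g]$. These are the standard consequences, due to Woodin, of closure under $M_n^\#$; cf.~\cite{PWIM} and \cite[\S 1]{MSW}.

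\bigskip
{\bf F3.} If $\sigma<\delta$ is a singular strong limit cardinal of uncountable cofinality, then $\sigma^{+K}=\sigma^+$. This is the weak covering lemma \cite{MSS}, in its usual form for the core model relative to $M_n^\#$.

\bigskip
{\bf F4.} Let $E\in V_\delta$ be an extender with countably closed support. Then $i_E\res K$ is the main branch embedding of a normal tree on $K$ with countably iterable models whose last model is $i_E(K)$. (This is \cite{Iter}, and Lemma 2.1 in the preprint version of \cite{Sch}.)

\bigskip
{\bf F5.} Plausibility is $\Pi^1_{n+1}$ in the codes. A countable ${\cal Q}$-structure for ${\cal P}$ which is $\omega_1+1$ iterable above ${\cal P}$ is plausible, and it is then the only plausible ${\cal Q}$-structure for ${\cal P}$. (Cf.~\cite[Lemmas 1.7 and 2.2]{PWIM}, \cite[\S 2]{MSW}.)

\bigskip
{\bf F6.} In ${\sf ZFC}$: let $\theta$ be inaccessible, let $\pi\colon\bar V\rightarrow V_\theta$ be elementary with $\bar V$ countable and transitive, and let ${\cal T}$ be a plus two tree of length at most $\omega$ on a rank initial segment of $\bar V$, viewed as a tree on $\bar V$. Then each model of ${\cal T}$ embeds into $V_\theta$ by an elementary map commuting with $\pi$. If $\lh({\cal T})=\omega$, then so does the limit model along some cofinal branch. (Cf.~\cite[Theorem 3.12]{IT}.)

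\bigskip
{\bf F7.} Let $N$ be a countable transitive model of ${\sf ZFC}$ in which a set ${\cal E}$ of nice extenders witnesses that $\lambda$ is Woodin, and let $y$ be a real. There is a normal tree of length $\omega$ on $N$, using extenders from the images of ${\cal E}$, such that for every cofinal well-founded branch $b$, $y$ lies in a $\Col(\omega,i_{0b}(\lambda))$-generic extension of $N_b$. The same holds for a countable mouse and its total extenders below a Woodin cardinal. This is Neeman's genericity iteration; cf.~\cite[Corollary 1.8]{Ne95} and \cite[\S 7]{Ne10}. Extenders enter its proof only as witnesses to Woodinness, so they may be drawn from any witnessing set.

\bigskip
{\bf F8.} Let $n\geq 2$, and write $M=M_{n-1}^\#$.

(a) If ${\cal E}$ witnesses that $\delta$ is Woodin, then the construction of \cite[\S 11]{FSIT} with background extenders from ${\cal E}$ (the ${\cal E}$-{\em construction}) has a countably iterable level $W\in V_\delta$ with core $M$. This is the universality of the construction at a Woodin cardinal, applied to the $\delta+1$ iterable mouse $M$.

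(b) Let $N$ be a transitive model of ${\sf ZFC}$ in which $W$ is a level of the ${\cal E}$-construction with core $M$. A normal non-dropping tree ${\cal S}$ of length $\omega$ on $M$ lifts to a tree on $N$ with the same tree order. The lifted tree uses extenders from the images of ${\cal E}$, its critical points increase along branches, and there are weak $0$-embeddings ${\cal M}^{\cal S}_k\rightarrow i_{0k}(W)$ commuting with the tree embeddings. (Cf.~\cite[\S 12]{FSIT}.)

(c) If such an ${\cal S}$ lives below the least Woodin cardinal of $M$, then exactly one cofinal branch, the {\em correct} one, has an iterable limit model. It is the branch whose ${\cal Q}$-structure is an initial segment of $M_{n-2}^\#({\cal M}({\cal S}))$. As the graph of $M_{n-2}^\#$ is $\Pi^1_n$, being the correct branch is $\Sigma^1_{n+1}$ in the codes. (Cf.~\cite{PWIM}, \cite{MSW}.)

(d) Let $\bar M$ be a countable active mouse with $n-1$ Woodin cardinals below the critical point $\kappa$ of its top extender, and let $g$ be generic over $\bar M$ for the collapse of the least of them. Then $(\bar M||\kappa)[g]$ is $\Sigma^1_{n-1}$ correct. (Cf.~\cite[\S 1]{MSW}.)

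\bigskip
By {\bf F5}, goodness is $\Pi^1_{n+1}$ in the codes, since the quantifiers in its definition range over countable sets computed from the frame.

\begin{lemma}\label{true}
Let $\sigma<\delta$ be such that $|V_\sigma|=\sigma$ and ${\rm cf}(\sigma)=\omega_1$. Then $H=(H_{\sigma^+};\in,K||\sigma^+)$ is a frame. If $\pi\colon\bar V\rightarrow V_\Omega$ is elementary, $\bar V$ is countable and transitive, and $\sigma,K\in{\rm ran}(\pi)$, then $\pi^{-1}(H)$ is good.
\end{lemma}

{\sc Proof.} Clause (a) of Definition \ref{frame} is clear, and (b) is {\bf F3}. As for (c), let $\eta\leq\sigma$ be a limit of inaccessibles. By {\bf F1} there is a ${\cal Q}$-structure ${\cal Q}\triangleleft K$ for $K||\eta$. Let $B\subset\eta$ be definable over ${\cal Q}$ and witness that $\eta$ is not Woodin in $K$, and let $A$ code $B$ and $K||\eta$.

Suppose that $\kappa$ is $A$-strong up to $\eta$. Given inaccessibles $\kappa<\nu<\nu'<\eta$, choose a nice $E$ of length $\nu'$ with critical point $\kappa$ and $i_E(A)\cap V_{\nu'}=A\cap V_{\nu'}$. As $K$ and $i_E(K)$ agree up to $\nu'$, the tree given by {\bf F4} uses only extenders of length $>\nu'$. The first extender on its main branch therefore agrees with $E\cap K$ up to $\nu'$. By the initial segment condition, the trivial completion of $(E\cap K)\res\nu$ is on the sequence of $K$. Thus $\kappa$ is $B$-strong up to $\eta$ in $K$, contrary to the choice of $B$.

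\bigskip
{\bf Claim.} Every full extender $E$ of $H$ is absorbed by a tree with countably iterable models whose tree order and sequence of extenders are in $H$.

\bigskip
{\sc Proof} of the Claim. Put $j=i_E^V$. Because $\sigma$ is a strong limit cardinal of cofinality $\omega_1$, we have
$$\theta:=j(\sigma)=\sup j[\sigma]<\sigma^+,$$
and {\bf F4} applies to $E$. Let ${\cal U}$ be the resulting tree, with embeddings $i_{\alpha\beta}$. As $E$ is full, all extenders of ${\cal U}$ have length $>\sigma$. Let $\alpha$ be the first node on the main branch with $i_{\alpha\infty}\res\theta={\rm id}$. Then $i_{0\alpha}$ agrees with $j$ on $K||\sigma$. It follows that $i_{0\alpha}(\sigma)=\theta$ and $i_{0\alpha}(K||\sigma)=j(K||\sigma)$.

Let $F$ be used on $[0,\alpha]_U$ to pass from $\beta$ to $\gamma$. Then $\crit(F)<\theta$. In fact $\crit(F)<i_{0\beta}(\sigma)$, since otherwise $i_{0\beta}$ would agree with $j$ on $\sigma$, giving $\theta\leq i_{0\beta}(\sigma)\leq\crit(F)$. Hence $\lh(F)<i_{0\gamma}(\sigma)\leq\theta$. By normality, every extender of ${\cal U}\res(\alpha+1)$ has length $<\theta$. So ${\cal U}\res(\alpha+1)$ may be viewed as a tree on $K||\sigma^+$, and it is as desired. \hfill $\square$ (Claim)

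\bigskip
Now let $\pi$ be given, and put $\bar H=\pi^{-1}(H)$. Pulling back the Claim, we see that every full extender of $\bar H$ is absorbed by a tree coded in $\bar H$ whose models are iterable. Such a tree has ${\cal Q}$-structures at limit stages by {\bf F1}, so it is plausible by {\bf F5}. Likewise, the ${\cal Q}$-structures in $K^{\bar H}$ are plausible.

A full tree on $\bar H$ may be viewed as a plus two tree on $\bar V$. Its models are then the images of $\bar H$, as $H_{\sigma^+}$ is closed under $\sigma$-sequences. By {\bf F6}, the previous paragraph applies to each of these models as well. \hfill $\square$

\bigskip
The next lemma adapts the zipper argument of \cite[\S 2]{IT} to full trees.

\begin{lemma}\label{unique}
Let $b$ and $c$ be cofinal well-founded branches through a full tree of length $\omega$ on a countable frame. Suppose that $K^{H_b}$ embeds elementarily into an initial segment of $K$, and that either $K^{H_c}$ does too or $H_c$ is good. Then $b=c$.
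\end{lemma}

{\sc Proof.} Suppose that $b\neq c$. Let $\eta$ be the smaller of the two ordinals $\sup\{\kappa_k\colon k+1\in d\}$, for $d\in\{b,c\}$. By (\ref{agree}), $H_b$ and $H_c$ have the same $V_\eta$ and the same $K||\eta$, and $\eta$ is a limit of inaccessibles in both. Let ${\cal Q}$ and $A$ be given by Definition \ref{frame} (c) in $H_b$. Now ${\cal Q}$ is iterable, and the corresponding ${\cal Q}$-structure of $K^{H_c}$ is plausible. By {\bf F5} they are equal, so $A\in H_c$.

Fix $m$ such that $b\cap c\subset m$ and such that, for both $d\in\{b,c\}$, $A\in{\rm ran}(i_{ld})$ for some $l\in d\cap m$. Put
$$Z=\{k\geq m\colon k+1\in b\cup c\}.$$
If $k\in Z$ and $k+1\in d$, then
\begin{equation}\label{zip}
i_{E_k}(A\cap V_{\kappa_k})\cap V_\gamma=A\cap V_\gamma\qquad\mbox{for }\gamma\leq\min(\eta,\sigma_k,\crit(i_{k+1,d})).
\end{equation}

Let $\kappa$ be the least of the $\kappa_k$, $k\in Z$. Let $\gamma\in(\kappa,\eta)$ be another one of them. Only finitely many $k\in Z$ have $\kappa_k<\gamma$. Take the largest such $k$, and say $k+1\in b$. Then $\crit(i_{k+1,b})\geq\gamma$. If $k'>k$ is least with $k'+1\in c$, then the predecessor of $k'+1$ is at most $k$, so $\gamma\leq\kappa_{k'}<\sigma_k$. By (\ref{agree}) and (\ref{zip}), the restrictions of $E_k$ witness in $H_b$ that $\kappa_k$ is $A$-strong up to $\gamma$.

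The relation ``is $A$-strong up to'' is transitive. By induction, $\kappa$ is therefore $A$-strong up to each such $\gamma$. These $\gamma$ are cofinal in $\eta$, which contradicts the choice of $A$. \hfill $\square$

\begin{lemma}\label{lift}
Let $H$ be a good frame, and let $N\in H$ be a transitive model of ${\sf ZFC}$ with $V_\lambda^N=V_\lambda^H$, where $\lambda<\sigma^H$. Let ${\cal E}\in N$ be a set of nice extenders of $V_\lambda^N$, each of which is a restriction of a full extender of $H$. Let ${\cal S}$ be a tree of length $\omega$ on $N$ which uses extenders from the images of ${\cal E}$ and whose critical points increase along branches.

Then there is a full tree on $H$ with the same tree order, together with elementary maps $\tau_k\colon{\cal M}_k^{\cal S}\rightarrow i_{0k}(N)$ which commute with the tree embeddings, where $\tau_0={\rm id}$.
\end{lemma}

{\sc Proof.} Let $F_k$ be the $k$th extender of ${\cal S}$, with critical point $\mu_k$ and length $\nu_k$. We maintain that $\tau_{k+1}$ and $\tau_k$ agree on $V_{\nu_k}$.

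Given $\tau_k$, choose a full extender $E_k$ of $H_k$ which has $\tau_k(F_k)$ as a restriction. Let $l$ be the predecessor of $k+1$. As $\mu_k<\nu_m$ for $l\leq m<k$, the maps $\tau_l$ and $\tau_k$ agree on $V_{\mu_k+1}$. In particular, $\kappa_k=\tau_l(\mu_k)<i_{0l}(\lambda)<\sigma_l$. Put $H_{k+1}=\Ult(H_l,E_k)$, and
$$\tau_{k+1}([a,f]_{F_k})=[\tau_k(a),\tau_l(f)]_{E_k}.$$
This is the map given by the shift lemma, followed by the factor map from the ultrapower by $\tau_k(F_k)$ into the one by $E_k$. The factor map is the identity on $V_{\tau_k(\nu_k)}$, so $\tau_{k+1}$ is as required. If $F_m$ is applied to ${\cal M}^{\cal S}_{k+1}$, then $\kappa_m=\tau_{k+1}(\mu_m)>\tau_{k+1}(\mu_k)=\kappa_k$. So the critical points still increase along branches. \hfill $\square$

\bigskip
In the same way, the shift lemma copies a full tree along an elementary embedding between good frames, and the copy is a full tree.

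\section{The construction.}

Let $\sigma$ be as in Lemma \ref{true}, and put $P=K||\sigma^+$. In $K$ we then have $P=H_{\sigma^+}$, $P||\sigma=V_\sigma$, and ${\rm cf}(\sigma)>\omega$.

The following theorem finds branches for a frame from an embedding of its core model alone.

\begin{thm}\label{inherit}
The following holds in $K$. Let $H$ be a good frame such that $K^H$ embeds elementarily into $P$. Then every full tree of length $\omega$ on $H$ has a cofinal branch $b$ such that $K^{H_b}$ embeds elementarily into $P$. In particular, $H_b$ is well-founded.
\end{thm}

{\sc Proof.} We first note that $K$ satisfies the following statement.

\bigskip
$(*)$ \ If $\bar P$ is countable, $\pi\colon\bar P\rightarrow P$ is elementary, and ${\cal U}$ is a plausible tree on $\bar P$, then all models of the copied tree $\pi{\cal U}$ are well-founded.

\bigskip
Indeed, in $V$ we may pull back the strategy for $P$ along $\pi$. The branches chosen by the pullback have iterable ${\cal Q}$-structures. By {\bf F5}, and because a branch is determined by its ${\cal Q}$-structure \cite[\S 6]{Outline}, ${\cal U}$ follows the pullback. So $(*)$ holds in $V$, and by {\bf F2} it holds in $K$.

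From now on we work in $K$. Let ${\cal T}$ be the given full tree, and let $\pi_0\colon K^H\rightarrow P$ be elementary. We shall build a coarse tree $\hat{\cal T}$ on $R_0=K$ with the same tree order as ${\cal T}$, with models $R_k$, extenders $\hat E_k$, and embeddings $\hat\imath_{lk}$. Write $P_k=\hat\imath_{0k}(P)$ and $\hat\sigma_k=\hat\imath_{0k}(\sigma)$. The extender $\hat E_k$ will have length $\hat\sigma_k$ and will be $\hat\sigma_k$-strong. We also build maps $\pi_k$, subject to the following conditions.

\bigskip
{\bf A}${}_{1,k}.\ $ $R_k$ is closed under $\omega$-sequences.

\bigskip
{\bf A}${}_{2,k}.\ $ $\pi_k\colon K^{H_k}\rightarrow P_k$ is elementary, and $\pi_k\circ i_{mk}=\hat\imath_{mk}\circ\pi_m$ on $K^{H_m}$ whenever $m<_Tk$.

\bigskip
{\bf A}${}_{3,k}.\ $ If $m<k$, then $\hat\sigma_m<\hat\sigma_k$, $P_m||\hat\sigma_m=P_k||\hat\sigma_m$, and $\pi_m$ agrees with $\pi_k$ on $K^{H_m}||\sigma_m$.

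\bigskip
Suppose that we have reached stage $k$. Put
$$C=K^{H_k}||\sigma_k,\qquad D=i^{H_k}_{E_k}(C),\qquad j=i^{H_k}_{E_k}\res C,\qquad p=\pi_k\res C.$$
The sets $C$, $D$, and $j$ are hereditarily countable, and $C$ is an initial segment of $D$. By {\bf A}${}_{1,k}$ we have $\pi_k\in R_k$. As $\hat\sigma_k$ has uncountable cofinality in $R_k$, the range of $p$ is bounded in $P_k||\hat\sigma_k$. Hence
\begin{equation}\label{bounded}
p\in P_k||\hat\sigma_k.
\end{equation}

\bigskip
{\bf Claim 1.} In $R_k$ there is a $(\pi_k(\kappa_k),\hat\sigma_k)$-extender $\hat E_k$ with the following properties, where $e$ is its ultrapower map on $R_k$.

(a) $e(\pi_k(\kappa_k))\geq\hat\sigma_k$ and $e(P_k)||\hat\sigma_k=P_k||\hat\sigma_k$.

(b) There is an elementary $\rho\colon D\rightarrow e(P_k||\hat\sigma_k)$ with $\rho\circ j=e(p)$ and $\rho\res C=p$.

\bigskip
{\sc Proof} of Claim 1. As $H$ is good, some plausible tree ${\cal U}$ on $K^{H_k}$ absorbs $E_k$. The model $R_k$ has the same reals as $K$, so ${\cal U}$ is plausible there, and $R_k$ satisfies $(*)$ for $P_k$. We may thus form $\pi_k{\cal U}$ inside $R_k$. Let $e'\colon P_k\rightarrow P'$ be its main branch embedding, and let $\tau$ be the last copy map. As the main branch does not drop and $P_k\models{\sf ZFC}^-$, $e'$ is fully elementary.

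All extenders of ${\cal U}$ are longer than the cardinal $\sigma_k$. Therefore $\tau\res C=p$, $P'||\hat\sigma_k=P_k||\hat\sigma_k$, $\crit(e')=\pi_k(\kappa_k)$, and $e'(\pi_k(\kappa_k))\geq\hat\sigma_k$. As ${\cal U}$ absorbs $E_k$, $\tau\res D$ embeds $D$ elementarily into $e'(P_k||\hat\sigma_k)$, and
$$\tau\circ j=e'\circ p=e'(p).$$
So (b) is true with $e'$ in place of $e$.

By (\ref{bounded}), all the parameters of this instance of (b) belong to $P'$, and $D$ is countable there. The tree of finite attempts to build $\rho$ is thus in $P'$, and it is ill-founded. By absoluteness, (b) for $e'$ holds {\em inside} $P'$.

Let $\hat E_k$ be the extender of length $\hat\sigma_k$ derived from $e'$. The factor map $t\colon\Ult(P_k,\hat E_k)\rightarrow P'$ is elementary and is the identity on $P_k||\hat\sigma_k$. Since $P_k$ is the $H_{\hat\sigma_k^+}$ of $R_k$, it follows that $\hat E_k$ is an extender of $R_k$, that $e(P_k)=\Ult(P_k,\hat E_k)$, and that (a) holds. Finally, $t$ fixes $C$, $D$, $j$, and $p$, and $t\circ e=e'$ on $P_k$. So (b) follows by the elementarity of $t$. \hfill $\square$ (Claim 1)

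\bigskip
Fix $\hat E_k$ and $\rho$ as in Claim 1. Let $l$ be the predecessor of $k+1$. We have $\pi_k(\kappa_k)=\pi_l(\kappa_k)<\hat\sigma_l$. By {\bf A}${}_{3,k}$, we may put $R_{k+1}=\Ult(R_l,\hat E_k)$, and the tree remains plus two. The model $R_{k+1}$ is well-founded by \cite{IT}. It is closed under $\omega$-sequences because $R_l$ and the support $P_k||\hat\sigma_k$ are. This gives {\bf A}${}_{1,k+1}$.

Write $i=i_{l,k+1}$ and $\hat\imath=\hat\imath_{l,k+1}$. The image of a set of rank $<\sigma_l$ under an ultrapower by $E_k$ depends only on $V_{\sigma_l}$, and similarly for $\hat\sigma_l$ and $\hat E_k$. So by (\ref{agree}) and {\bf A}${}_{3,k}$, for every $X\in K^{H_l}||\sigma_l$ we have $i(X)=j(X)$ and $\hat\imath(\pi_l(X))=e(p(X))$. Thus
\begin{equation}\label{key}
\rho(i(X))=\hat\imath(\pi_l(X))\qquad\mbox{for all }X\in K^{H_l}||\sigma_l.
\end{equation}

\bigskip
{\bf Claim 2.} Every element of $K^{H_{k+1}}$ has the form $i(h)(u)$, where $h\in K^{H_l}$ is a function, ${\rm dom}(h)\in K^{H_l}||\sigma_l$, and $u\in i({\rm dom}(h))$.

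\bigskip
{\sc Proof} of Claim 2. Consider an element $[a,f]$, where $f\in H_l$ takes its values in $K^{H_l}$. By replacement, ${\rm ran}(f)$ is contained in a proper initial segment of $K^{H_l}$. As $\sigma_l$ is the largest cardinal of $K^{H_l}$, there is some $h\in K^{H_l}$ with domain $\sigma_l$ and ${\rm ran}(f)\subset{\rm ran}(h)$. Write $f=h\circ g$, where $g\in H_l$ maps into $\sigma_l$. In $H_l$, ${\rm cf}(\sigma_l)=\omega_1<\kappa_k$, so $g$ is bounded by some $\zeta<\sigma_l$ on a set of $(E_k)_a$-measure one. Then $[a,f]=i(h\res\zeta)([a,g])$. \hfill $\square$ (Claim 2)

\bigskip
For $h$ and $u$ as in Claim 2 we have $u\in D$, and we define
$$\pi_{k+1}(i(h)(u))=\hat\imath(\pi_l(h))(\rho(u)).$$
Given a formula $\varphi$, let $X=\{v\in{\rm dom}(h)\colon K^{H_l}\models\varphi(h(v))\}$. Then $X\in K^{H_l}||\sigma_l$, and (\ref{key}) yields
\begin{eqnarray*}
K^{H_{k+1}}\models\varphi(i(h)(u)) & \Longleftrightarrow & u\in i(X)\\
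& \Longleftrightarrow & \rho(u)\in\hat\imath(\pi_l(X))\\
& \Longleftrightarrow & P_{k+1}\models\varphi(\hat\imath(\pi_l(h))(\rho(u))).
\end{eqnarray*}
The same computation applies to tuples. So $\pi_{k+1}$ is well-defined and elementary. Taking $h$ to be constant shows that it commutes with the tree embeddings, which gives {\bf A}${}_{2,k+1}$.

Now take $h$ to be the identity on $K^{H_l}||\kappa_k$. Every $u\in C$ lies in $i({\rm dom}(h))$, and $\pi_{k+1}(u)=\rho(u)=\pi_k(u)$. Together with Claim 1 (a), this gives {\bf A}${}_{3,k+1}$.

This finishes the construction of $\hat{\cal T}$. View $\hat{\cal T}$ as a tree on $V_\theta$ for some large inaccessible $\theta$ (of $K$). Let $\bar V$ be the transitive collapse of a countable elementary substructure of $V_\theta$ containing $P$, ${\cal T}$, and the sequence of the pairs $(\hat E_k,\pi_k)$. By {\bf F6}, the collapse of $\hat{\cal T}$ has a cofinal branch $b$ whose limit model embeds into $V_\theta$, commuting with the uncollapse. The collapses of the maps $\pi_k$, $k\in b$, induce an elementary embedding of $K^{H_b}$ into that model's version of $P$. Composing, we embed $K^{H_b}$ into $P$. As $H_b$ and $K^{H_b}$ have the same ordinals, $H_b$ is well-founded. \hfill $\square$

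\section{Correctness.}

We now prove Theorem \ref{main}. By {\bf F2}, $\Sigma^1_{n+3}$ statements go up from $K$ to $V$. So suppose that
$$V\models\exists x\,\forall y\,\exists z\ \psi(x,y,z),$$
where $\psi$ is $\Pi^1_n$ in a real $r\in K$. We shall find in $K$ a good frame which contains a candidate for $x$, and then use Theorem \ref{inherit} to verify that candidate.

If $n\geq2$, let $M=M_{n-1}^\#$. Say that a premouse $W$ {\em refutes} $(x,y,z)$ if there are $\bar M$, $\kappa$, and $g$ such that

\medskip
(i) $\bar M$ is a countable active premouse with a weak $0$-embedding into $W$,

(ii) $\kappa$ is the critical point of the top extender of $\bar M$, $\bar M$ has $n-1$ Woodin cardinals below $\kappa$, and $g$ is generic over $\bar M$ for the collapse of the least of them, and

(iii) $r,x,y,z\in(\bar M||\kappa)[g]$ and $(\bar M||\kappa)[g]\models\neg\psi(x,y,z)$.

\medskip
If $n=1$, we ignore $W$ and let ``$W$ refutes $(x,y,z)$'' mean $\neg\psi(x,y,z)$. In either case, if $W$ is countably iterable and refutes $(x,y,z)$, then $\psi(x,y,z)$ is false. For $n\geq 2$ this follows from {\bf F8} (d), as $\neg\psi$ is $\Sigma^1_n$.

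Let $T$ be a tree on $\omega\times\omega\times\gamma$, for an ordinal $\gamma$. The statement ``$W$ refutes $(x,y,z)$ for some $(y,z)\in p[T]$'' says that a certain search tree, built from $T$, $W$, $x$, and $r$, is ill-founded. It is therefore absolute for transitive models of ${\sf ZFC}^-$.

\begin{defn}\label{cert}
A {\em certificate} is a tuple $(H,N,\lambda,{\cal E},T,W,x)$ with the following properties.

(a) $H$, $N$, $\lambda$, and ${\cal E}$ are as in Lemma \ref{lift}, ${\cal E}$ witnesses in $N$ that $\lambda$ is Woodin, and $T,W,x,r\in N$.

(b) In $N$, $\Col(\omega,\lambda)$ forces that $\forall y\,\exists z\ (y,z)\in p[T]$.

(c) $W$ refutes no $(x,y,z)$ with $(y,z)\in p[T]$.

\noindent If $n\geq2$, we also require the following.

(d) In $N$, $W$ is a level of the ${\cal E}$-construction with core $M$.

(e) Let ${\cal S}$ be a tree on $M$ as in {\bf F8} (c), with correct branch $c$. Let ${\cal T}$ be a full tree on $H$ with the same tree order. Suppose that there are weak $0$-embeddings ${\cal M}^{\cal S}_k\rightarrow i^{\cal T}_{0k}(W)$ commuting with the tree embeddings. Then $H^{\cal T}_c$ is a good frame.
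\end{defn}

Being a certificate is $\Pi^1_{n+1}$ in the codes, in the parameters $r,M\in K$. For (e), notice that its hypothesis is $\Sigma^1_{n+1}$ by {\bf F8} (c), while its conclusion is $\Pi^1_{n+1}$.

\bigskip
{\bf Claim 1.} There are some $\sigma$ as in Lemma \ref{true} and a certificate $(H,\dots)$ such that $K^H$ embeds elementarily into $K||\sigma^+$.

\bigskip
{\sc Proof} of Claim 1. Fix $x$ such that $\forall y\,\exists z\ \psi(x,y,z)$. Above $\delta$ there are $n-1$ Woodin cardinals and a measurable cardinal above those. By \cite{PD}, $\{(y,z)\colon\psi(x,y,z)\}=p[T]$ for some $\delta^+$-homogeneous tree $T$. The associated Martin-Solovay tree projects to $\{y\colon\neg\exists z\ (y,z)\in p[T]\}$, both in $V$ and in $V^{\Col(\omega,\delta)}$. Its projection is empty in $V$, and hence also in the extension. So $\Col(\omega,\delta)$ forces that $\forall y\,\exists z\ (y,z)\in p[T]$. Only $2^\delta$ many ordinals are needed to witness this. Shrinking and collapsing $T$, we may assume that $T\in V_\Omega$, and we still have $\psi(x,y,z)$ for all $(y,z)\in p[T]$.

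Let ${\cal E}$ be the set of nice extenders $F\in V_\delta$ such that, for arbitrarily large $\nu<\delta$, $F$ is a restriction of a nice extender $E$ of length $\nu$ with $i_E(K)||\nu=K||\nu$. Then ${\cal E}$ witnesses that $\delta$ is Woodin. For let $A\subset V_\delta$, and let $\kappa$ be $(A,K)$-strong up to $\delta$, as witnessed by nice extenders $E_\nu$ of arbitrarily large lengths $\nu<\delta$. For each inaccessible $\mu\in(\kappa,\delta)$, unboundedly many $E_\nu$ have the same restriction to $\mu$, and that restriction is in ${\cal E}$. If $n\geq 2$, let $W$ be given by {\bf F8} (a).

Choose $X\prec V_\Omega$ of size $<\delta$ which contains all these objects and satisfies $X\cap V_\delta=V_\lambda$ for some $\lambda<\delta$. Let $N$ be its transitive collapse, and let $T^N$ be the image of $T$. Then $p[T^N]\subset p[T]$. Choose $\sigma$ as in Lemma \ref{true} with $N\in V_\sigma$. Each member of ${\cal E}\cap V_\lambda$ is a restriction of a full extender of $(H_{\sigma^+};\in,K||\sigma^+)$: take a witness $E$ of length $>\sigma$, and cut it down to $\sigma$.

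Finally, let $\pi\colon\bar V\rightarrow V_\Omega$ be elementary, where $\bar V$ is countable and transitive and ${\rm ran}(\pi)$ contains $K$ and the tuple
$$((H_{\sigma^+};\in,K||\sigma^+),\,N,\,\lambda,\,{\cal E}\cap V_\lambda,\,T^N,\,W,\,x).$$
We claim that the preimage $(H,\dots)$ of this tuple is a certificate. Clauses (a) through (d) follow from elementarity and Lemma \ref{true}.

To check (e), view ${\cal T}$ as a tree on $\bar V$. By {\bf F6}, the limit model along some cofinal branch $c'$ embeds into $V_\Omega$, commuting with $\pi$. By Lemma \ref{true}, $H^{\cal T}_{c'}$ is good. Also, ${\cal M}^{\cal S}_{c'}$ has a weak $0$-embedding into $W$, and is therefore iterable. So $c'=c$ by {\bf F8} (c).

The required embedding is $\pi\res K^H$. \hfill $\square$ (Claim 1)

\bigskip
Fix such a $\sigma$, and put $P=K||\sigma^+$.

\bigskip
{\bf Claim 2.} In $K$, there is a certificate $(H,\dots)$ such that $K^H$ embeds elementarily into $P$.

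\bigskip
{\sc Proof} of Claim 2. Let $g$ be $\Col(\omega,\sigma^+)$-generic over $V$. By {\bf F2}, the certificate from Claim 1 is still one in $V[g]$. There, the existence of a certificate whose core model embeds into $P$ is a $\Sigma^1_{n+2}$ statement about $r$, $M$, and a real of $K[g]$ coding $P$. So it holds in $K[g]$.

By {\bf F2} again, there is a tree in $K$ which searches for a code of a certificate together with an elementary embedding of its core model into $P$. This tree is ill-founded in $K[g]$, and hence in $K$. \hfill $\square$ (Claim 2)

\bigskip
From now on we work in $K$. Fix $(H,N,\lambda,{\cal E},T,W,x)$ as in Claim 2.

\bigskip
{\bf Claim 3.} Suppose that $\psi(x,y,z)$ fails. Then there are a good frame $H'$ and an elementary $i\colon H\rightarrow H'$ such that $K^{H'}$ embeds elementarily into $P$ and $i(W)$ refutes $(x,y,z)$.

\bigskip
{\sc Proof} of Claim 3. If $n=1$, take $H'=H$. Let $n\geq2$, and let $w$ be a witness to the $\Sigma^1_n$ statement $\neg\psi(x,y,z)$. By {\bf F7}, there is a tree ${\cal S}$ on $M$ which makes $(r,x,y,z,w)$ generic at the least Woodin cardinal. Its correct branch $c$ is in $K$, since $K$ is closed under $M_{n-2}^\#$.

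Lift ${\cal S}$ to $N$ by {\bf F8} (b), and then to a full tree ${\cal T}'$ on $H$ by Lemma \ref{lift}. Let $H'=H^{{\cal T}'}_c$, and let $i$ be the branch embedding. By Definition \ref{cert} (e), $H'$ is good. The model ${\cal M}^{\cal S}_c$ has a weak $0$-embedding into $i(W)$, so $i(W)$ refutes $(x,y,z)$ by {\bf F8} (d).

By Theorem \ref{inherit}, ${\cal T}'$ has a cofinal branch along which the core model embeds into $P$. By Lemma \ref{unique}, that branch is $c$. \hfill $\square$ (Claim 3)

\bigskip
{\bf Claim 4.} $\forall y\,\exists z\ \psi(x,y,z)$.

\bigskip
{\sc Proof} of Claim 4. Let $y$ be a real. Let ${\cal S}$ be the tree on $N$ which {\bf F7} gives for $y$, and lift it to a full tree ${\cal T}$ on $H$ by Lemma \ref{lift}. By Theorem \ref{inherit}, there is a cofinal branch $b$ such that $K^{H_b}$ embeds into $P$. The model ${\cal M}^{\cal S}_b$ embeds into $i^{\cal T}_{0b}(N)$. It is therefore well-founded, and $y$ is generic over it. By Definition \ref{cert} (b), there is some $z$ with
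$$(y,z)\in p[i^{\cal S}_{0b}(T)]\subset p[i^{\cal T}_{0b}(T)].$$

Suppose that $\psi(x,y,z)$ fails. Let $i\colon H\rightarrow H'$ be as in Claim 3, and copy ${\cal T}$ to a full tree on $H'$. Theorem \ref{inherit}, applied to $H'$, gives a cofinal branch $b'$ of the copy whose limit model $H^*$ is well-founded and such that $K^{H^*}$ embeds into $P$. The copy maps embed $H_{b'}$ into $H^*$, so $K^{H_{b'}}$ also embeds into $P$. By Lemma \ref{unique}, $b'=b$.

The resulting embedding $i^*\colon H\rightarrow H^*$ thus factors through both $H_b$ and $H'$. The first factorization gives $(y,z)\in p[i^*(T)]$. The second shows that $i^*(W)$ refutes $(x,y,z)$. By absoluteness, $H^*$ contains a pair with these two properties. By the elementarity of $i^*$, this contradicts Definition \ref{cert} (c). \hfill $\square$ (Claim 4)

\bigskip
We have shown that $K\models\exists x\,\forall y\,\exists z\ \psi(x,y,z)$. \hfill $\square$ (Theorem \ref{main})

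\section{An application.}

Kechris asked whether, given sharps, separation for ${\bf\Sigma}^1_3$ implies ${\bf\Delta}^1_2$ determinacy. Hjorth saw that this can be derived from the $\Sigma^1_3$ correctness of $K$; cf.~\cite[\S 7]{CMIP}. With Theorem \ref{main}, the same reasoning works at the higher levels, in the presence of the appropriate Woodin cardinals.

\begin{cor}\label{unif}
Let $n>0$, and assume that there are $n$ Woodin cardinals with a measurable cardinal above them. If $M_{n+1}^\#(z_0)$ does not exist for some real $z_0$, then ${\bf\Sigma}^1_{n+3}$ has the uniformization property.
\end{cor}

{\sc Proof.} It suffices to uniformize each $\Pi^1_{n+2}(r)$ relation $A$, where $r\geq_Tz_0$, by a $\Sigma^1_{n+3}(r)$ relation. Let $A^*(z,x)$ hold if and only if there is a countable, sound, $(n+1)$-small, $\Pi^1_{n+2}$ iterable $(r\oplus z)$-premouse ${\cal N}$ projecting to $\omega$ such that $x$ is the first real in the order of constructibility of ${\cal N}$ for which $A(z,x)$ holds in $V$. This relation is $\Sigma^1_{n+3}(r)$.

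Suppose that $\exists x\,A(z,x)$. By Theorem \ref{main}, relativized, some ${\cal M}\triangleleft K(r\oplus z)$ projecting to $\omega$ contains such an $x$. So $\exists x\,A^*(z,x)$. Every ${\cal N}$ as above satisfies ${\cal N}\trianglelefteq{\cal M}$ or ${\cal M}\trianglelefteq{\cal N}$. This is the comparison lemma behind {\bf F5}, one level up, and it applies because $M_n^\#(u)$ exists for all reals $u$ (cf.~\cite[Lemma 2.2]{PWIM}, \cite[\S 2]{MSW}). Hence there is only one $x$ with $A^*(z,x)$. \hfill $\square$

\begin{cor}
Let $n\geq2$ be even, and assume that there are $n$ Woodin cardinals with a measurable cardinal above them. The following are equivalent.

(a) $M_{n+1}^\#(z)$ exists for every real $z$.

(b) ${\bf\Delta}^1_{n+2}$ determinacy holds.

(c) ${\bf\Pi}^1_{n+3}$ has the uniformization property.

(d) ${\bf\Sigma}^1_{n+3}$ has the separation property.
\end{cor}

{\sc Proof.} That (a) implies (b) is in \cite{Ne95}. That (b) implies (c) is the second periodicity theorem, and (c) implies (d) by way of reduction; cf.~\cite{Mos}. If (a) fails, then ${\bf\Sigma}^1_{n+3}$ has the reduction property by Corollary \ref{unif}. As it has a universal set, it cannot also have the separation property. \hfill $\square$

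\bigskip
We have not settled whether the large cardinals in Theorem \ref{main} can be weakened to the existence of $M_n^\#(u)$ for all reals $u$. For $n=0$, this is the old question whether sharps for reals suffice for $\Sigma^1_3$ correctness.

\end{document}
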